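\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\BS}{\mathbb B}
\newcommand{\veps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\pa}{\partial}
\newcommand{\dd}{\mathrm d}
\newcommand{\om}{\omega}
\newcommand{\pp}{\mathsf p}
\newcommand{\qq}{\mathsf q}
\newcommand{\hx}{\hat x}
\newcommand{\hy}{\hat y}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{\textsc{\Large\textbf{Blow-up caused by arbitrarily weak magnetic fields\\ and lifespan of the ideal MHD in two space dimensions}}}
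\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsubsection*{Abstract}
{\footnotesize We prove that an arbitrarily weak smooth magnetic field can make a planar ideal fluid singular, long before the Alfv\'en time. For every $k$ and every small $\veps>0$, we construct $C^\infty$ finite energy data for the unforced ideal MHD equations on $\R^2$, with vorticity bounded by $1$ and magnetic field of size at most $\veps$ in $H^k$. Their solutions blow up at one point, before a time independent of $\veps$. The magnetic field remains bounded by $\veps$ up to the singularity. As a consequence, for velocities in the unit ball of $H^k$, the shortest lifespan is smaller than any negative power of $\veps$.

The proof has three ingredients: vorticities spread over many scales, which produce a large strain with prescribed changes of sign; the parametric amplification, by that strain, of Alfv\'en waves in a thin sheet; and a Lagrangian stability estimate whose growth rate does not involve the size of the current.}

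\paragraph*{\small 2020 Mathematics Subject Classification:}{\footnotesize 35Q35 (primary); 35B44, 76W05, 76B03 (secondary).}
\paragraph*{\small Keywords:}{\footnotesize ideal MHD; finite time blow-up; lifespan in $2$-D; Els\"asser variables; parametric resonance.}

{\footnotesize\tableofcontents}

\section{Introduction}

This paper deals with the formation of singularities for the ideal incompressible MHD system, set in $\R_+\times\R^2$:
\begin{equation}\label{eq:MHD}
\begin{cases}
\pa_tu+u\cdot\nabla u+\nabla\Pi=b\cdot\nabla b\\
\pa_tb+u\cdot\nabla b=b\cdot\nabla u\\
\dv u=\dv b=0\,.
\end{cases}
\end{equation}
Here $u$ is the velocity, $b$ the magnetic field and $\Pi$ the total pressure. We denote by $\om=\curl u$ the vorticity and by $j=\curl b$ the current. There is no external force and no boundary. For $b\equiv0$ one finds the planar Euler equations, whose smooth solutions are global.

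\subsection{On the planar ideal magnetohydrodynamics}

\subsubsection{Previous results}

System \eqref{eq:MHD} is locally well-posed in $H^k$ for $k>2$; see \cite{Sch}, \cite{Sec} and \cite{CF}. Caflisch, Klapper and Steele \cite{CKS} proved that a solution can be continued as long as $\|\om\|_{L^\infty}+\|j\|_{L^\infty}$ is integrable in time. Global solutions exist for small localised perturbations of a uniform magnetic field, by the work \cite{BSS} of Bardos, Sulem and Sulem. Klapper \cite{Kla} found obstructions to the collapse of a magnetic null point in finite time.

Cobb and Fanelli studied the regime of weak magnetic fields in \cite{CF} and \cite{CF2}. They showed that the lifespan tends to infinity when $b_0$ tends to $0$. To express their result, let $T(u_0,b_0)$ be the lifespan of the solution with divergence-free datum $(u_0,b_0)\in H^\infty=\bigcap_kH^k$, and set
\[
\mc T_k(\veps):=\inf\big\{T(u_0,b_0)\;\big|\;\|u_0\|_{H^k}\le1\,,\ \|b_0\|_{H^k}\le\veps\big\}\,.
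\]
For $k\ge4$ and small $\veps$, the bounds of \cite{CF} give
\begin{equation}\label{eq:CF}
\mc T_k(\veps)\ge c\,\log\log\log(1/\veps)\,.
\end{equation}
Whether the lifespan can be finite was left open there.

In three dimensions, singularities from smooth data have recently been obtained for the Euler equations, in \cite{OAI} and by Alp\"oge, Buckmaster and Coiculescu \cite{ABC}. Dai and Yang \cite{DY} have constructed singular axisymmetric MHD flows with a toroidal magnetic field. These constructions belong to the multi-scale programme initiated by C\'ordoba and Mart\'inez-Zoroa (see \textsl{e.g.} \cite{CMZ}): each scale amplifies a finer one, which then takes its place.

\subsubsection{Motivations}

The mechanisms of those works are absent in the plane. There is no vortex stretching, and no direction of symmetry along which the field could act as a buoyancy. Moreover, a wave is either carried away along the field lines, or it is almost constant along them, and then it is almost a shear flow. To our knowledge, the literature contains no example of blow-up from smooth finite energy data for \eqref{eq:MHD}.

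Even a single such example would say little about weak fields. By the scaling $(u,b)\mapsto\veps(u,b)(\veps t,\cdot)$, it would only give $\mc T_k(\veps)\le C/\veps$. This is the Alfv\'en time, at which a field of size $\veps$ is expected to matter. One may then suspect that \eqref{eq:CF} reflects the method of proof, and that the true lifespan is a power of $1/\veps$. We show that this is not the case.

\subsection{Contents of the paper and outline of the main results}

Here is a rough form of our main result; see Section \ref{s:results} for the precise statements.

\begin{thm}
For every $k$, there are smooth finite energy solutions of \eqref{eq:MHD}, with $\|\om_0\|_{L^\infty}\le1$ and $\|b_0\|_{H^k}$ arbitrarily small, which blow up before a fixed time. Moreover, $\mc T_k(\veps)=O(\veps^{-\delta})$ for every $\delta>0$.
\end{thm}

The solution is close to a sum of \emph{generations}, which concentrate at the origin. The vorticity of each one is odd in both variables, and is spread over about $K\gg1$ dyadic scales. The strain it creates at the origin is therefore $K$ times larger than the vorticity itself. This logarithmic gain goes back to Bahouri and Chemin \cite{BC}. It is central in the works of Denisov \cite{Den} and of Kiselev and \v Sver\'ak \cite{KS}, and Elgindi \cite{Elg} used the same gain to reduce the Biot--Savart law to its leading term. In logarithmic coordinates, the dynamics of a generation becomes a simple transport model. We solve that model so that the strain at the origin changes sign at prescribed times.

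Each generation produces the next one as follows. First, it stretches a tiny magnetised region into a thin horizontal sheet. If $\lambda(t)$ is the stretching factor, a displacement $f$ along a field line of the sheet obeys, to leading order,
\[
\pa_t(\lambda^2\pa_tf)=\kappa^2\lambda^2\,\pa_{\hx}^2f\,,
\]
where $\hx$ is a material coordinate and $\kappa\ll1$ is the Alfv\'en frequency. Next, $\lambda$ oscillates $n$ times, with a ratio $e^L\gg1/\kappa$ between its extreme values. Each oscillation applies to the wave a multiple of $\pa_{\hx}^2$, of size $\kappa^2e^{2L}$. This is a strong form of the parametric resonance of Alfv\'en waves, known in physics from \cite{ZR} and \cite{LZ}. It allows us to create an arbitrary vorticity pattern from a negligible seed. Finally, the sheet is compressed until the pattern is no longer thin. Its magnetic field is then negligible again, and the pattern is a new and faster generation.

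This gives a solution with a very small force. As in \cite{OAI} and \cite{ABC}, the force can be removed because the gain exceeds any power of the frequency; we also borrow from \cite{ABC} the use of slowly increasing orders of approximation. An additional difficulty is that the current in the sheet is exponentially larger than the strain, so the usual energy estimates are useless. We replace them by a nonlinear stability estimate for the Lagrangian displacement, the unknown used by Frieman and Rotenberg \cite{FR}.

\subsubsection*{Structure of the paper}

Section \ref{s:results} contains the statements. In Section \ref{s:tools} we prove the formula for the strain and the stability estimate. In Section \ref{s:model} we fix the parameters and solve the model. Sections \ref{s:active} and \ref{s:sheet} describe the evolution and the creation of one generation, in a given external flow. The generations are put together in Section \ref{s:proof}.

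\section{Statement of the main results}\label{s:results}

\begin{thm}\label{th:main}
Let $k\ge6$ and $N\ge1$ be integers. There exist $T_*>0$ and $\veps_*>0$ with the following property. For every $\veps\in\,]0,\veps_*]$, there is a divergence-free datum $(u_0,b_0)\in H^\infty(\R^2)$, with $\om_0$ and $b_0$ supported in the unit disc and
\[
\|\om_0\|_{L^\infty}\le1\,,\qquad\|u_0\|_{H^k}\le\veps^{-1/N}\,,\qquad\|b_0\|_{H^k}\le\veps\,,
\]
such that the corresponding solution of \eqref{eq:MHD} has lifespan $T\le T_*$. Moreover:
\begin{enumerate}[(i)]
\item one has
\[
\lim_{t\to T}\|\om(t)\|_{L^\infty}=\int_0^T\|\om(t)\|_{L^\infty}\,\dd t=\limsup_{t\to T}\|j(t)\|_{L^\infty}=+\infty\,;
\]
\item $\|b(t)\|_{L^\infty}\le\veps$ for all $t<T$, and $\om,j\in L^\infty\big([0,T[\,;L^q\big)$ for all $1\le q<+\infty$;
\item all the space derivatives of $u$ and $b$ remain bounded up to time $T$ outside any neighbourhood of the origin.
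\end{enumerate}
\end{thm}

Multiplying the datum by $\veps^{1/N}$ multiplies the lifespan by $\veps^{-1/N}$. We thus obtain the following counterpart of \eqref{eq:CF}.

\begin{cor}
For all $k\ge4$ and $\delta>0$, one has $\mc T_k(\veps)\le\veps^{-\delta}$ for all small enough $\veps$.
\end{cor}

\begin{rmk}
Theorem \ref{th:main} shows that the convergence $T(u_0,b_0)\to+\infty$ as $b_0\to0$ is not uniform over smooth vorticities bounded in $L^1\cap L^\infty$, whatever Sobolev norm is used for $b_0$. It also shows that $L^\infty$ cannot be replaced by any $L^q$, $q<+\infty$, in the criterion of \cite{CKS}.
\end{rmk}

\begin{rmk}
Our solutions are symmetric and finely tuned, and we do not claim that they are stable. The exact order of $\mc T_k(\veps)$ remains unknown.
\end{rmk}

\section{Tools}\label{s:tools}

\subsection{Vorticity formulation with an external velocity}

We write $z=(x,y)$, $\nabla^\perp=(-\pa_y,\pa_x)$ and $\{f,g\}=\nabla^\perp f\cdot\nabla g$. We set $\BS=\nabla^\perp\Delta^{-1}$ and $E=\mathrm{diag}(-1,1)$. Given a divergence-free field $V$, we consider the system
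\begin{equation}\label{eq:ext}
\pa_t\om+u\cdot\nabla\om=\{A,\Delta A\}\,,\qquad\pa_tA+u\cdot\nabla A=0\,,\qquad u=\BS\om+V\,,
\end{equation}
with $b=\nabla^\perp A$ and $j=\Delta A$. For $V=0$, this is \eqref{eq:MHD}. We say that $(\om,A)$ is \emph{symmetric} if $\om$ is odd in $x$ and in $y$, while $A$ is even in $x$ and odd in $y$. A velocity field is symmetric if it has a stream function which is odd in $x$ and in $y$. For symmetric $V$, the evolution preserves these properties.

The Els\"asser vorticities $\om^\pm=\om\pm j$ solve
\begin{equation}\label{eq:els}
\big(\pa_t+(u\mp b)\cdot\nabla\big)\om^\pm=\pm\mc S\,,\qquad\mc S=-2\sum_l\pa_lu\cdot\nabla\pa_lA-\Delta V\cdot\nabla A\,.
\end{equation}
Assume that $\nabla V$ and all its space derivatives are bounded and continuous. The usual commutator and product estimates give, for $h_k=\|(\om^+,\om^-)\|_{H^k}$ and $h_{-1}=0$,
\begin{equation}\label{eq:Hk}
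h_k'\le C_k\big(1+\|(\nabla V,\nabla u,\nabla b)\|_{L^\infty}\big)h_k+C_k\|\nabla V\|_{C^{k+1}}\big(h_{k-1}+\|b\|_{L^2}\big)\,.
\end{equation}
As for $V=0$, data in $C^\infty_c$ therefore give rise to a unique smooth solution. It depends continuously on the data and on $V$, and can be continued as long as $\nabla u$ and $\nabla b$ are bounded. The support of the pair $(\om,A)$ is carried by the flow of $u$.

\subsection{The strain of a slowly varying vorticity}

For $K\ge1$, we introduce the logarithmic coordinates
\[
\xi=-K^{-1}\log|x|\,,\qquad\eta=-K^{-1}\log|y|\,,\qquad\rho(z)=\min(\xi,\eta)\,.
\]
With a function $\Omega(\xi,\eta)$ we associate the vorticity $\om_\Omega(z)=-\frac\pi2\sgn(xy)\,\Omega(\xi,\eta)$. The next statement is a version, for the gradient, of the key lemma of \cite{KS}.

\begin{lemma}\label{l:strain}
Let $\Omega$ be Lipschitz and compactly supported. Then
\[
\Big|\nabla\BS\om_\Omega(z)-K\Big(\int_{-\infty}^{\rho(z)}\Omega(r,r)\,\dd r\Big)E\Big|\le C\,,
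\]
where $C$ depends on the Lipschitz norm and on the support of $\Omega$, but not on $K$.
\end{lemma}

\begin{proof}
Let $\psi=\Delta^{-1}\om_\Omega$. We may assume $0<y\le x$. We split the integral giving $\nabla^2\psi(z)$ into three parts.

On $\{|z'|\ge4|z|\}$, we evaluate the kernel at $z=0$, at the price of an error $O(1)$. By symmetry, only the mixed derivative remains. It equals
\[
2\int_{x',y'>0,\ |z'|\ge4|z|}\frac{x'y'}{|z'|^4}\,\Omega(\xi',\eta')\,\dd z'\,.
\]
Replacing $\xi'$ and $\eta'$ by $-K^{-1}\log|z'|$ costs $O(1/K)$ on each of $O(K)$ dyadic annuli. In polar coordinates, this gives the main term.

On the disc $D=B(z,x/2)$, one has $|\pa_{x}\om_\Omega|\le C/x$. One integration by parts shows that $D$ contributes $O(1)$ to $\pa_x\nabla\psi(z)$. By the Poisson equation, it also contributes $O(1)$ to $\pa_y^2\psi(z)$.

On the remaining region, of area $O(x^2)$, the kernel is $O(x^{-2})$.
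\end{proof}

We will often use the following fact. Let $u$ be symmetric and $\sigma$ be Lipschitz. If $|\nabla u-K\sigma(\rho)E|\le c$ on a rectangle centred at the origin, then integration from the axes gives there
\begin{equation}\label{eq:avg}
\big|u_1/x+K\sigma(\rho)\big|+\big|u_2/y-K\sigma(\rho)\big|\le2c+2\|\sigma'\|_{L^\infty}\,.
\end{equation}

\subsection{A stability estimate which tolerates large currents}

Fix a divergence-free field $b_\circ\in C^\infty_c$, and set $\pa_\circ=b_\circ\cdot\nabla$ and $\Box=\pa_t^2-\pa_\circ^2$. A family of area preserving diffeomorphisms $X(t)\in\mathrm{Id}+H^\infty$ defines two fields by
\[
u\circ X=\pa_tX\,,\qquad b\circ X=\pa_\circ X\,.
\]
They are divergence-free and solve the second equation of \eqref{eq:MHD}. The first equation holds with a force $f$ if and only if the $1$-form $(\Box X-f\circ X)\cdot\dd X$ is closed.

Let $\bar X$ define a solution $(\bar u,\bar b)$ with force $f$ on $I=[t',t'']$. Let $X$ define a smooth solution without force near $t''$. We set $Y=X-\bar X$ and
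\[
\mc E_m=\|(Y,\pa_tY,\pa_\circ Y)\|_{H^m}\,,\qquad\mc F(\bar u,\bar b)=\|\nabla(\bar b\cdot\nabla\bar b)\|_{L^\infty}+\|(\bar b\cdot\nabla)\nabla\bar u\|_{L^\infty}\,.
\]

\begin{prop}\label{p:stab}
Let $k\ge6$, $\Lambda\ge2$ and $\mu\in[1,\Lambda]$. Assume that
\begin{gather}
\sup_I\big\|(\nabla\bar X,\pa_t\bar X,\pa_\circ\bar X,\Box\bar X)\big\|_{W^{k+1,\infty}}\le\Lambda\,,\label{eq:H1}\\
\int_I\Big(\|\nabla\bar u\|_{L^\infty}+\mu+\mu^{-1}\mc F(\bar u,\bar b)\Big)\dd t\le\log\Lambda\,.\label{eq:H2}
\end{gather}
There is a constant $C$, depending only on $k$ and on a bound for $\|b_\circ\|_{C^{k+2}}$, such that the following holds. If $\mf e:=\mc E_k(t'')+\sup_I\|f\|_{H^k}\le\Lambda^{-2C}$, then $X$ exists on all of $I$, and $\sup_I\mc E_k\le\Lambda^C\mf e$.
\end{prop}

\begin{proof}
We argue backwards in time, as long as $\mc E_k\le\Lambda^{-C_1}$ for a large constant $C_1$. We write $\equiv$ for equality up to a closed form, and $v\times\dd w=v_1\dd w_2-v_2\dd w_1$. Subtracting the equations and the area constraints, we find
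\begin{align}
\mc LY:=\Box Y\cdot\dd\bar X-Y\cdot\dd\Box\bar X&\equiv-\Box Y\cdot\dd Y-(f\circ\bar X)\cdot\dd\bar X\,,\label{eq:curl}\\
Y\times\dd\bar X&\equiv-\tfrac12\,Y\times\dd Y\,.\label{eq:div}
\end{align}

\emph{Step 1: the acceleration.} As $b_\circ$ is divergence-free, $\pa_t$ and $\pa_\circ$ satisfy the Leibniz rule for the Poisson bracket. We take the exterior derivative of both identities, and apply $\Box$ to the second one. This expresses the curl and the divergence of $\Box Y\circ\bar X^{-1}$ as sums of brackets. Apart from the force, each bracket pairs one of $Y,\pa_tY,\pa_\circ Y$ with a function of $\bar X$, with another one of these three, or with $\Box Y$. Brackets are divergences, so the elliptic estimate holds also at the $L^2$ level. After absorbing the term $\Lambda^C\mc E_k\|\Box Y\|_{H^k}$, we get
\begin{equation}\label{eq:box}
\|\Box Y\|_{H^m}\le\Lambda^C(\mc E_m+\mc E_k^2+\mf e)\qquad\text{for }0\le m\le k\,.
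\end{equation}

\emph{Step 2: a divergence-free unknown.} Let $|\beta|=m\le k$. Denote by $R_m$ any quantity bounded by $\Lambda^C(\mc E_{m-1}+\mc E_k^2+\mf e)$, with $\mc E_{-1}=0$. We apply $\pa^\beta$ to \eqref{eq:curl} and \eqref{eq:div}. In the quadratic terms, we use $g\,\dd h\equiv-h\,\dd g$ to put $\dd$ on the factor with fewer derivatives. Since $k\ge6$, that factor is then bounded in $L^\infty$.

Relation \eqref{eq:div} becomes $(\pa^\beta Y+g_\beta)\times\dd\bar X\equiv0$. The Leibniz rule and \eqref{eq:box} give
\[
\big\|(g_\beta,\pa_tg_\beta,\pa_\circ g_\beta,\Box g_\beta)\big\|_{L^2}\le R_m\,.
\]
Thus $\zeta=(\pa^\beta Y+g_\beta)\circ\bar X^{-1}$ is divergence-free. Relation \eqref{eq:curl} becomes
\[
\mc L(\zeta\circ\bar X)\equiv F_\beta\cdot\dd\bar X\,,\qquad\|F_\beta\|_{L^2}\le C\|(Y,\pa_\circ Y)\|_{H^m}+R_m\,.
\]
The first term of this bound comes from $[\pa^\beta,\pa_\circ^2]Y$, and carries no power of $\Lambda$.

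\emph{Step 3: the energy.} Let $D_t=\pa_t+\bar u\cdot\nabla$, $v=D_t\zeta-\zeta\cdot\nabla\bar u$ and $h=\bar b\cdot\nabla\zeta$. Then $\dv v=0$. The field $\mf a=D_t\bar u-\bar b\cdot\nabla\bar b$ satisfies $\mf a\circ\bar X=\Box\bar X$ and $\curl\mf a=\curl f$. Hence, in Eulerian variables and up to a term $O(|\nabla f||\zeta|)$, the form $\mc L(\zeta\circ\bar X)$ corresponds to the vector field $D_t^2\zeta-\bar b\cdot\nabla h-\zeta\cdot\nabla\mf a$. Since $D_t^2\zeta=D_tv+v\cdot\nabla\bar u+\zeta\cdot\nabla D_t\bar u$ and $[D_t,\bar b\cdot\nabla]=0$, we obtain
\[
\begin{cases}
D_t\zeta=v+\zeta\cdot\nabla\bar u\\
D_tv-\bar b\cdot\nabla h+\nabla\Pi_\beta=-v\cdot\nabla\bar u-\zeta\cdot\nabla(\bar b\cdot\nabla\bar b)+F_\beta\circ\bar X^{-1}+O(|\zeta|)\\
D_th-\bar b\cdot\nabla v=h\cdot\nabla\bar u+\zeta\cdot(\bar b\cdot\nabla)\nabla\bar u\,.
\end{cases}
\]
Set $e_m^2=\sum_{|\beta|=m}\big(\|v\|_{L^2}^2+\|h\|_{L^2}^2+\mu^2\|\zeta\|_{L^2}^2\big)$. In the energy balance, the pressure and the terms $\bar b\cdot\nabla h$ and $\bar b\cdot\nabla v$ disappear, so that
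\[
|e_m'|\le C\big(\|\nabla\bar u\|_{L^\infty}+\mu+\mu^{-1}\mc F\big)e_m+R_m\,.
\]
We also have $\mc E_m\le\Lambda^Ce_m+R_m$ and $e_m\le\Lambda^C\mc E_m+R_m$. Gr\"onwall's lemma and an induction on $m$ yield $\sup\mc E_k\le\Lambda^C(\mf e+\sup\mc E_k^2)$. This closes the continuity argument. The resulting $H^k$ bound on $(u,b)$ allows us to continue the solution to all of $I$.
\end{proof}

\section{Parameters and the logarithmic model}\label{s:model}

\subsection{Choice of the parameters}\label{ss:param}

Each generation $i\ge0$ has three parameters $(d_i,W_i,K_i)$, with $d_i$ an integer. When the generation is fixed we drop the index, and a prime refers to generation $i+1$. We set
\[
n=d^2\,,\qquad L=WK\,,\qquad Q=(d+2n+3)W\,.
\]
We always require
\begin{equation}\label{eq:adm}
d\ge d_*\,,\qquad W\ge W_*(d)\,,\qquad K\ge K_*(d,W)\,,
\end{equation}
where the thresholds are large and nondecreasing. A small number $\gamma(d)\in\,]0,1/100]$ will be fixed in Section \ref{s:active}; it is chosen before $W_*$. Consecutive generations are related by
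\[
K'=d^3K\,,\qquad d'\in\{d,d+1\}\,,\qquad W'\in\{W,2W\}\,.
\]
In particular $d^3L\le L'\le2d^3L$. Since $K_i\to+\infty$, any triple satisfying \eqref{eq:adm} is the first term of a sequence satisfying \eqref{eq:adm}, with $(d_1,W_1)=(d_0,W_0)$ and $d_i\to+\infty$. Indeed, it is enough to wait before each increase of $W$ or of $d$.

From now on, $C$ and $C_k$ do not depend on the parameters. By $C_*$ we denote a constant which depends on $d$ and $W$, but not on $K$. Thus $C_*$ is smaller than any given positive power of $K$.

The length scales, time scales and starting times are given by $r_0=\tau_0=1$, $t_0=t_1=0$ and
\[
r'=r\,e^{-(d+2)L}\,,\qquad\frac{K'}{\tau'}=Q'\,\frac K\tau\,,\qquad t_{i+1}=t_i+Q_i\tau_i\quad(i\ge1)\,.
\]
We have $Q'\tau'=d^3\tau\le Q\tau/2$. So $t_i$ converges to some $T\le2d_0^3$, and $T-t_i\le2Q_i\tau_i$. We also have
\begin{equation}\label{eq:scales}
r_i\le\tau_i\le1\,,\qquad\log(1/r_i)\le L_i\,,\qquad\log(1/\tau_i)\le(\log K_i)^2\,.
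\end{equation}

To work \emph{in the units of generation $i$} means to use the variables $z/r_i$ and $s=(t-t_i)/\tau_i$, and the unknowns $\tau_i\om$ and $\tau_ir_i^{-2}A$. This leaves \eqref{eq:ext} unchanged. For $i\ge1$, three times play a special role in those units:
\[
s_1=W\,,\qquad s_2=(d+1)W\,,\qquad s_3=Q-\gamma(d')W\,.
\]
Generation $i+1$ is \emph{born} at $s_1$. It is stretched on $[s_1,s_2]$, amplified on $[s_2,s_3]$, and \emph{released} at $s_3$.

\subsection{A solution of the model with prescribed reversals}

Let $\chi$ be smooth and nondecreasing, equal to $0$ on $]-\infty,0]$ and to $1$ on $[1,+\infty[\,$. We define
\[
\pp(s)=2\chi(s)-2\chi(s-s_1)+2\sum_{m=0}^{2n}(-1)^m\chi(s-s_2-mW)\,,\qquad\qq(s)=\chi(s-1)\,.
\]
Let $a:[s_-,2Q]\to[1/(2Q),2/Q]$ be continuous, where $-C_*\le s_-\le0$. This function represents the strain of the older generations. We set
\begin{equation}\label{eq:sigma}
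\sigma^0(s,\rho)=\pp(s)\chi(\rho)-\qq(s)\chi(\rho-1)\,,\qquad\sigma=a(s)+\sigma^0\,.
\end{equation}
Apart from transitions of unit duration, $\sigma^0(s,\rho)$ behaves as follows for $\rho\ge2$. It equals $1$ on $[2,s_1]$ and $-1$ on $[s_1,s_2]$. It then takes the values $1$ and $-1$ in turn, $n$ times each, on intervals of length $W$. It equals $1$ after $Q-2W$.

In view of Lemma \ref{l:strain}, the limit of the Euler equations as $K\to+\infty$ is
\begin{equation}\label{eq:model}
\pa_s\Omega+\sigma\big(s,\min(\xi,\eta)\big)(\pa_\xi-\pa_\eta)\Omega=0\,,\qquad\Omega(s,\rho,\rho)=\pa_\rho\sigma(s,\rho)\,.
\end{equation}
Its characteristics solve $\dot\xi=-\dot\eta=\sigma$. We allow $\xi=+\infty$, which corresponds to the axis $x=0$.

\begin{lemma}\label{l:model}
Let $\sigma$ be given by \eqref{eq:sigma}.
\begin{enumerate}[(i)]
\item A characteristic with $\eta(0)\le13$ satisfies $\eta\le13$ on $[0,2Q]$, and $\int_0^{2Q}|\dot\eta|\,\dd s\le Cn$.
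\item System \eqref{eq:model} has a solution on $[s_-,2Q]$, with Lipschitz norm at most $C_*$, such that $\Omega(0)$ is supported in $[-5,2]\times[0,9]$. It depends continuously on $a$, and $\sup|\Omega(s)|\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\sigma\ge a>0$ if $s\le s_1$ or $\rho\le1$. We also have $\sigma\ge1$ if $2\le s\le s_1$ and $\rho\ge1$. As $W$ is large, it follows that
\begin{equation}\label{eq:eject}
\eta(0)\le13\ \text{ and }\ \xi(2)\ge1\qquad\Longrightarrow\qquad\eta(s)<1\ \text{ for all }s\ge s_1\,.
\end{equation}
If instead $\xi(2)<1$, then $\xi$ never goes below $\xi(2)$ after time $2$. In both cases $\eta\le13$. Between two transitions of $\pp$ and $\qq$, and at $\rho\le0$, the only dependence on time is through $a$, whose integral on $[0,2Q]$ is at most $4$. On such an interval, let $\Psi$ be the function of $\eta$ whose derivative is minus the sign of $\sigma^0$ along the characteristic line. Then $|\dot\eta|\le\frac{\dd}{\dd s}\Psi(\eta)+2a$. As $\sigma^0=0$ for $\eta\le0$, the oscillation of $\Psi$ on $\{\eta\le13\}$ is at most $13$. There are $O(n)$ such intervals, and each transition contributes at most $3$. This proves (i).

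For (ii), consider a characteristic starting from $(\xi,\eta)$ at $s=0$. The quantity $c=(\xi+\eta)/2$ is constant along it. Let $s_c$ be the first time in $[0,2Q]$ at which $\xi\ge\eta$, with $s_c=2Q$ if there is none. We define $\Omega$ by transporting
\[
\Omega(0,\xi,\eta)=\chi(\xi+5)\,\big(\pp(s_c)\chi'(c)-\qq(s_c)\chi'(c-1)\big)\,.
\]
This function vanishes unless $-5\le\xi\le\eta$ and $0\le c\le2$, which gives the support. For $c\le1$ the speed is at least $1/(2Q)$, so $s_c$ is Lipschitz. For $c\ge1$ only $\min(s_c,2)$ matters, and it is Lipschitz for the same reason. Both depend continuously on $a$.

It remains to check the values on the diagonal. A characteristic with $\xi(0)<-4$ stays in $\{\xi<0\}$, so the cut-off plays no role. If $c\le1$ or $s\le s_1$, a characteristic which lies on the diagonal at time $s\ge0$ does so for the first time, so $s_c=s$. If $1<c<2$ and $s>s_1$, then \eqref{eq:eject} forces $s_c\ge2$, whence $\qq(s_c)=1=\qq(s)$. For $s<0$, both sides of the identity vanish. Finally, $\sup|\Omega|$ is conserved, and it is at least $\max\chi'\ge1$.
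\end{proof}

For generation $0$, we take instead $a=0$, $\sigma=\sigma^0=\chi(\rho)$ and the stationary solution
\[
\Omega=\chi'\big((\xi+\eta)/2\big)\,\chi(\xi+5)\,\chi(\eta+5)\,.
\]
It is supported in $[-5,7]^2$, and property (i) is obvious. In all cases, we denote by $\widetilde\Omega$ a mollification of $\Omega$ in $(\xi,\eta)$ at scale $1/K$. Then $|\widetilde\Omega-\Omega|\le C_*/K$, and the derivatives of $\om_{\widetilde\Omega}$ along $x\pa_x$ and $y\pa_y$ are bounded independently of $K$.

\section{Evolution of a generation after its release}\label{s:active}

In this section we work in the units of a fixed generation, and $\gamma=\gamma(d)$. Let $M$ satisfy $L/(2d^3)\le M\le L$. It will be $L_{i-1}$ if $i\ge1$, and $L_0$ if $i=0$. Let $\sigma$ and $\Omega$ be as above, and let $s_+\le2Q$. We assume that $V$ is symmetric, and that on $[s_-,s_+]$
\begin{equation}\label{eq:hypV}
V=Ka(s)Ez+V^r\,,\quad\|\nabla V^r\|_{C^2}\le1\,,\quad\|\nabla V^r\|_{C^k}\le e^{C_kK}\,,\quad K\int_{s_-}^0a\le2\gamma M\,.
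\end{equation}
At time $s_-$, we are given a symmetric pair $(\om,A)\in C_c^\infty$ such that
\begin{equation}\label{eq:hypD}
\|\om-\om_\Omega\|_{L^\infty}\le\frac{C_*}K\,,\qquad\|\om\|_{C^k}+e^{M/2}\|A\|_{C^k}\le e^{2\gamma kM}\quad(1\le k\le d)\,.
\end{equation}
We assume that its support has measure at most $e^{3dM}$, and is contained in the set
\begin{equation}\label{eq:hypS}
|z|\le e^{(d+1)M}\,,\qquad\eta\le13+\int_{s_-}^0a\,.
\end{equation}

\begin{prop}\label{p:active}
Under these assumptions, the solution of \eqref{eq:ext} exists on $[s_-,s_+]$, and:
\begin{enumerate}[(i)]
\item $\|\om-\om_\Omega\|_{L^\infty}\le C_*/K$ and $|\nabla\BS\om-K\sigma^0(s,\rho)E|\le K^{1/2}$;
\item along the trajectories in the support, $|z|$ grows at most by the factor $e^{3\gamma M}$, and $|y|\ge e^{-14K}$ for $s\ge0$;
\item $\|b\|_{W^{1,\infty}}\le e^{-M/20}$ and $\mc F(u,b)\le1$;
\item $\|(\om,A)(s)\|_{H^k}\le\exp\big(C_k(dM+K\max(s,0))\big)$ for $k\le d-2$.
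\end{enumerate}
\end{prop}

\begin{proof}
Set $p=d^6$, $\Theta=e^{\gamma M}$ and $\mf d=\|\om-\om_\Omega\|_{L^\infty}$. As $W\ge W_*(d)$, we have $e^{CnK}\le\Theta^{1/2}$. We argue by continuity, assuming that the support lies in $B(0,e^{2dM})$ and that
\[
\mf d\le K^{-2/3}\,,\qquad\|b\|_{W^{1,\infty}}\le e^{-M/20}\,,\qquad\|\nabla\om\|_{L^p}\le e^M\,.
\]

\emph{Step 1: comparison with the model.} On the support of $\om_\Omega$ one has $|x|,|y|\ge\Theta^{-3}$, so $|\nabla\om_\Omega|\le\Theta^3$. Thus the $C^{1/2}$ norm of $\om-\om_\Omega$ and the radius of its support are at most $e^{C_*K}$. The classical logarithmic estimate for singular integrals and Lemma \ref{l:strain} give
\begin{equation}\label{eq:grad}
|\nabla\BS\om-K\sigma^0E|+|\nabla u-K\sigma E|\le C_*(1+K\mf d)\,.
\end{equation}
The function $\om_\Omega$ is transported by $u_\sigma=K\sigma(s,\rho(z))Ez$. Its derivatives along $x\pa_x$ and $y\pa_y$ are bounded by $C_*/K$. By \eqref{eq:els},
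\[
\big(\pa_s+(u-b)\cdot\nabla\big)(\om^+-\om_\Omega)=\mc S-(u-u_\sigma)\cdot\nabla\om_\Omega+b\cdot\nabla\om_\Omega\,.
\]
By \eqref{eq:avg} and \eqref{eq:grad}, the right-hand side is at most $C_*(K^{-1}+\mf d)$. Since $|j|\le1/K$, Gr\"onwall's lemma gives $\mf d\le C_*/K$. Together with \eqref{eq:grad}, this proves (i).

\emph{Step 2: the trajectories.} By \eqref{eq:avg} and Gr\"onwall's lemma, in the coordinates $(\xi,\eta)$ each trajectory stays within $C_*/K$ of a characteristic of \eqref{eq:model}. Let
\[
\mf m(s,z)=K|\sigma(s,\rho(z))|+K^{1/2}\,.
\]
This function bounds $1+|\nabla u|$, $|u_1/x|$ and $|u_2/y|$. For a trajectory in the support, \eqref{eq:hypV}, \eqref{eq:hypS} and Lemma \ref{l:model} give $\eta\le14$ for $s\ge0$, and $|z|\ge\Theta^{-3}$ for all $s$. They also give
\begin{equation}\label{eq:TV}
\int_{s_-}^{s}\mf m\le2\gamma M+CnK\le3\gamma M\,.
\end{equation}
This proves (ii), as well as $\|b\|_{L^\infty}\le e^{-3M/10}$. Notice that \eqref{eq:TV} is much smaller than the integral of $\|\nabla u\|_{L^\infty}$.

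\emph{Step 3: the magnetic field.} Let $w=\exp\big(-C_0\int_{s_-}^s\mf m\big)$, where the integral is taken along the trajectories, and let $\varphi=\mf m^{1/p}w$. On the support, \eqref{eq:TV} and $|\nabla\mf m|\le C_*/|z|$ give
\[
\Theta^{-3C_0}\le w\le1\,,\qquad|\nabla w|\le\Theta^7w\,,\qquad|\nabla\varphi|\le\Theta^8\,.
\]
The constant $C_0$ will depend only on $p$. We fix $\gamma(d)$ so that $\Theta^{3C_0+20}\le e^{M/200}$. Differentiating \eqref{eq:els}, we get, on the support,
\[
\big|\big(\pa_s+(u\mp b)\cdot\nabla\big)\nabla\om^\pm\big|\le C\big(\mf m|\nabla\om^\pm|+\mf m|\nabla^2b|+|\nabla b||\nabla^2\BS\om|+1\big)\,.
\]
The $L^p$ estimate for the div-curl system, applied to $\varphi\,\pa_lb$, gives
\[
\|\varphi\nabla^2b\|_{L^p}\le C_p\|\varphi\nabla j\|_{L^p}+C_p\Theta^8e^{3dM/p}\,.
\]
By the smallness of $b$, we have $|b\cdot\nabla w|\le w$ and $\|\nabla b\|_{L^\infty}\|\nabla^2\BS\om\|_{L^p}\le\|w\nabla\om\|_{L^p}$. Therefore
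\[
\frac{\dd}{\dd s}\sum_\pm\|w\nabla\om^\pm\|_{L^p}^p\le p\,(C_p-C_0)\sum_\pm\|\varphi\nabla\om^\pm\|_{L^p}^p+\Theta^{9p}e^{3dM}\,.
\]
We take $C_0=C_p$, and obtain $\|\nabla\om^\pm\|_{L^p}\le\Theta^{3C_0+10}e^{3dM/p}\le e^{M/100}$. The Gagliardo--Nirenberg inequality, with $\theta=p/(2p-2)\le2/3$, then gives
\[
\|\nabla b\|_{L^\infty}\le C_p\|b\|_{L^\infty}^{1-\theta}\|\nabla j\|_{L^p}^\theta\le C_p\,e^{-9M/100}\,.
\]
All the assumptions of the continuity argument have been improved. So the solution exists on $[s_-,s_+]$.

\emph{Step 4: higher norms.} By \eqref{eq:grad}, the integral of $\|(\nabla V,\nabla u)\|_{L^\infty}$ up to time $s$ is at most $C(M+K\max(s,0))$. Then (iv) follows from \eqref{eq:Hk}, by induction on $k$. As $QK\le Cd^5M$, we deduce $\|\nabla^3(\BS\om,b)\|_{L^p}\le e^{Cd^5M}$. We interpolate with Step 3, using
\[
\|g\|_{L^\infty}\le C_p\|g\|_{L^p}^{1-2/p}\|\nabla g\|_{L^p}^{2/p}\,.
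\]
Since $p=d^6$, this gives $\|\nabla^2(u,b)\|_{L^\infty}\le e^{M/10}$. Hence $\mc F\le1$.
\end{proof}

\section{Creation of the next generation in a thin sheet}\label{s:sheet}

We work in the units of a generation $i\ge1$, on the interval $[s_1,s_3]$. In this section, we set
\[
\gamma=\gamma(d')\,,\qquad\nu=\frac\gamma{2n+2}\,,\qquad\kappa=e^{-L/2}\,,\qquad\Phi=(r'/r)^2=e^{-2(d+2)L}\,.
\]
The letter $P$ denotes any quantity $e^{cK}$, where $c$ depends only on $d$. All the numbers of derivatives and of iterations used below depend only on $d$. Hence, by \eqref{eq:adm}, we may assume $C_*\le P\le e^{\nu L/2}$. We write $f\approx g$ when $f\le Pg$ and $g\le Pf$.

We are given a symmetric field $V$, continuous in time and harmonic in the rectangle $\{|x|<2,\ |y|<e^{-14K}\}$, where it satisfies
\begin{equation}\label{eq:hypV2}
|\nabla V-K\sigma(s,\rho)E|\le2K^{1/2}\,.
\end{equation}
We are also given a smooth target $\om_*(\hx,\hy)$, odd in both variables and supported in the set $\{e^{-10K'}\le|\hx|,|\hy|\le e^{10K'}\}$. We assume $|\om_*|\le C_*$ and $\|\om_*\|_{C^k}\le e^{C_kK'}$.

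\begin{prop}\label{p:sheet}
There is a symmetric pair $(\om,A)\in C^1\big([s_1,s_3];C^\infty_c\big)$, which depends continuously on $V$ and $\om_*$, with the following properties for $k\le2d$.
\begin{enumerate}[(i)]
\item Its support lies in $\{|x|\le1,\ |y|\le e^{-L}\}$ and has measure at most $e^{-3L}$. One has $\|(\om,A)\|_{C^k}\le e^{2(k+1)dL}$. At time $s_1$, $\om=0$ and $\|A\|_{C^k}\le e^{(4k-2d)L}$.
\item It solves \eqref{eq:ext} up to errors whose $C^k$ norms are at most $e^{(2k+2-d)dL}$ on $[s_1,s_2]$ and $e^{-d^3L}$ on $[s_2,s_3]$. In the equation for $A$, the second bound holds at all times.
\item One has $\|\nabla\BS\om\|_{L^\infty}+\int_{s_1}^{s_3}\mc F(u,b)\le C_*$ and $\|b\|_{L^\infty}\le e^{-dL}$. Moreover, $\|j\|_{L^q}\le e^{-L/4}$ for $1\le q\le d/5$, while $\|j(s_2)\|_{L^\infty}\ge e^{3L}$.
\item At time $s_3$, the support lies in $B(0,e^{-3L/2})$. At that time, in the units of generation $i+1$, one has $|y|\ge e^{-\gamma L-12K'}$ on the support, and, for $k\ge1$,
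\[
\Big\|\om-\frac{\tau'}\tau\,\om_*\big(e^{-\gamma L}x,e^{\gamma L}y\big)\Big\|_{L^\infty}\le\frac1{K'}\,,\qquad\|\om\|_{C^k}+\kappa^{-1}\|A\|_{C^k}\le e^{2\gamma kL}\,.
\]
\end{enumerate}
\end{prop}

The rest of the section is devoted to the proof.

\subsection{Geometry of the sheet}

Write $\nabla V(s,0)=S(s)E$, and define
\[
\lambda(s)=\exp\Big(-\int_{s_1}^sS\Big)\,,\qquad\lambda^*(s)=\max_{[s_1,s]}\lambda\,,\qquad\ell_0=\frac\lambda{\lambda^*}\,,
\]
\[
\ell_1=\Phi^{1/2}e^{\gamma L}\frac\lambda{\lambda(s_3)}\,,\qquad\delta=\frac\Phi{\ell_1}\,,\qquad\alpha=\frac{\ell_1}\delta\,,\qquad(\hx,\hy)=\Big(\frac x{\ell_1},\frac y\delta\Big)\,.
\]
The sheet will have length $\ell_0$. The wave will have length $\ell_1$, thickness $\delta$ and aspect ratio $\alpha$. The coordinates $\hx$ and $\hy$ are constant along the flow of $SEz$.

By \eqref{eq:hypV2}, $\log\lambda$ is piecewise affine, up to an error $O(nK)$. It rises from $0$ to $dL$ on $[s_1,s_2]$. It then goes $n$ times down to $(d-1)L$ and back, and finally decreases to $(d-2+\gamma)L$. Therefore
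\begin{equation}\label{eq:sizes}
\ell_1\approx e^{-2dL}\lambda\,,\qquad\delta\approx e^{-4L}/\lambda\,,\qquad\ell_0\ge e^{-2L}/P\,,\qquad\ell_1\le Pe^{-dL}\ell_0\,.
\end{equation}
On $[s_2-1,s_3]$ we have $\ell_1\approx e^{-dL}\ell_0$. There, up to factors $P$, the ratio $\alpha$ goes $n$ times from $e^{4L}$ to $e^{2L}$ and back, and then decreases to $e^{2\gamma L}$.

Let $\vartheta$ be an even cut-off, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set $R=e^{11K'}$. Let $g$ be odd and supported in $\{1/(2R)\le|\hy|\le4R\}$, with $g(\hy)=\hy$ for $1/R\le|\hy|\le3R$, and with derivatives bounded by $P$. We set $\mc D=\pa_s+V\cdot\nabla$, and define $A^0$ by
\[
\mc DA^0=0\,,\qquad A^0(s_1)=\kappa\,\Phi\,\vartheta(e^{3K}x)\,g(\hy)\,.
\]
We call \emph{sheet} the support of $A^0(s)$. All the pairs $(\om,A)$ considered below are supported in it.

\begin{lemma}\label{l:traj}
Consider a trajectory of $V$ in the sheet, starting from $(x_0,y_0)$, and let $J=\exp\int_{s_1}^s\pa_xV_1$. Then
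\[
|x|\approx|x_0|J\,,\qquad|y|\approx|y_0|/J\,,\qquad J\approx\frac{\ell_0}{|x_0|+1/\lambda^*}\,.
\]
Moreover, $|x|\le\min(1,P\ell_0)$ and $e^{-12K'}\delta\le|y|\le Pe^{-2L}$.
\end{lemma}

\begin{proof}
We argue as long as $|y|\le e^{-L}$. Then $\sigma(s,\rho)=\sigma(s,\xi)$. By \eqref{eq:avg}, each of $V_1/x$, $\pa_xV_1$ and $-V_2/y$ equals $-K\sigma(s,\xi)+O(K^{1/2})$. The time integral of these errors is less than $K$. This gives the first two relations, within factors $e^K$.

Since $\sigma(s,1)\ge1/(2Q)$, the inequality $\xi\ge1$ persists. Next,
\[
\frac{\dd}{\dd s}\log\frac{|x|}\lambda=-K\big(\sigma(s,\xi)-\sigma(s,2)\big)+O(K^{1/2})\,.
\]
The difference in brackets is nonnegative for $\xi\ge1$, and vanishes for $\xi\ge2$. The first fact bounds $|x|/\lambda$ from above. The second one, used from the last time at which $\xi\le2$ (or from $s_1$), bounds it from below. We find
\[
e^{-3K}\min\big(|x_0|,1/\lambda^*\big)\le|x|/\lambda\le e^K\min\big(|x_0|,1/\lambda^*\big)\,.
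\]
This gives the formula for $J$ within a factor $e^{5K}$; the case $x_0=0$ follows by continuity. In particular $\ell_0/P\le J\le e^{5K}\lambda$. As $\delta(s_1)/(2R)\le|y_0|\le Pe^{-4L}$, the bounds on $|y|$ follow from \eqref{eq:sizes}. They close the argument.
\end{proof}

\subsection{Anisotropic estimates}

Let $\ell$ be either $\ell_0$ on $[s_1,s_3]$, or $\ell_1$ on $[s_2-1,s_3]$. In both cases $\delta\le P\ell$. By Lemma \ref{l:traj}, along the trajectories
\begin{equation}\label{eq:mono}
(\ell/J)(s)\le P\,(\ell/J)(\tilde s)\qquad\text{for }\tilde s\le s\,.
\end{equation}
Let $\|F\|_k$ be the sum of the $L^\infty$ norms of the derivatives of $F$, up to order $k$, along $\ell\pa_x$, $x\pa_x$ and $y\pa_y$. It is equivalent to the supremum of $(\ell+|x|)^{m}|y|^{l}|\pa_x^m\pa_y^lF|$ for $m+l\le k$. We measure vorticities and magnetic potentials by
\[
|\om|_k=\Phi^{-1}\ell\,\|y\,\om\|_k\qquad\text{and}\qquad|A|_k=\Phi^{-1}\|A\|_k\,.
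\]

\begin{lemma}\label{l:transp}
For functions supported in the sheet, forward transport by $V$ increases these two norms at most by a factor $P$.
\end{lemma}

\begin{proof}
Fix a trajectory and a time $s$. At each time $\tilde s\le s$, we centre the coordinates on the trajectory, and divide them by
\[
e_1=(\ell+|x|)(s)\,\frac{J(\tilde s)}{J(s)}\qquad\text{and}\qquad e_2=|y(s)|\,\frac{J(s)}{J(\tilde s)}\,.
\]
By Lemma \ref{l:traj} and \eqref{eq:mono}, at time $\tilde s$ we have $|x|/P\le e_1\le P(\ell+|x|)$ and $e_2\approx|y|$.

As $V$ is harmonic, its derivatives are bounded by $P$ on $\{|x|\le1,\ |y|\le e^{-15K}\}$. By symmetry, $|\pa_y^lV_1|\le P|x|$, $|\pa_x^lV_2|\le P|y|$ and $|\pa_yV_1|\le P|xy|$. So, in the new coordinates, all the derivatives of the velocity at the centre are bounded by $P$. Its Jacobian matrix has zero diagonal, and its upper entry is at most $Py^2\le Pe^{-4L}$. The product of the bounds for the two off-diagonal entries is less than $Q^{-2}$. Hence the linearised flow is bounded by $P$ between any two times.

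By induction, the higher derivatives of the backward flow are also bounded by $P$. The chain rule gives the claim for $\|\cdot\|_k$. Finally, by \eqref{eq:mono}, the weight $\ell|y|$ increases at most by a factor $P$.
\end{proof}

For $U=(\om,A)$, system \eqref{eq:ext} reads $\mc DU=\mc Q(U,U)$, where
\[
\mc Q(U,\tilde U)=(\mc Q_1,\mc Q_2)=\Big(\{A,\Delta\tilde A\}-\{\Delta^{-1}\om,\tilde\om\}\,,\ -\{\Delta^{-1}\om,\tilde A\}\Big)\,.
\]

\begin{lemma}\label{l:bil}
For symmetric pairs supported in the sheet, one has
\begin{gather}
\|\om\|_k\le P\,\frac{\ell_1}\ell\,|\om|_k\,,\qquad\|\pa_x\BS\om\|_k\le P\,\frac\Phi{\ell^2}\,|\om|_{k+1}\,,\label{eq:sup}\\
|\mc Q_1|_k\le P\alpha\,|A|_{k+1}|\tilde A|_{k+3}+P\,\frac\Phi{\ell^2}\,|\om|_{k+1}|\tilde\om|_{k+1}\,,\qquad|\mc Q_2|_k\le P\,\frac\Phi{\ell^2}\,|\om|_{k+1}|\tilde A|_{k+1}\,.\notag
\end{gather}
\end{lemma}

\begin{proof}
On the sheet, $\pa_x$ costs $1/\ell$ and $\pa_y$ costs $1/|y|\le P/\delta$. Since $\Phi=\ell_1\delta$ and $\delta\le P\ell$, this gives the first inequality and the bound for $\{A,\Delta\tilde A\}$.

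Let $\psi=\Delta^{-1}\om$. If $\Gamma$ is homogeneous of degree $-1$ and smooth away from the origin, then
\[
x\pa_x(\Gamma*\om)=\Gamma*(x\pa_x\om)+\pa_x(x\Gamma)*\om\,,
\]
and $\pa_x(x\Gamma)$ is a kernel of the same type. The same holds for $y\pa_y$. The integral of $|y'|^{-1}|z-z'|^{-1}$ over the sheet is at most $C\log^2(P/\delta)\le P$. Hence $\|\nabla\psi\|_k\le P\|y\om\|_k$. As $\psi$ is odd in $y$, the same bound holds for $\|\psi/y\|_k$. We conclude by writing $\{\psi,F\}=\pa_x(\psi/y)\,y\pa_yF-\pa_y\psi\,\pa_xF$.
\end{proof}

\subsection{Proof of Proposition \ref{p:sheet}}

We denote by $\mc D^{-1}$ the integration along the trajectories of $V$, from the left end of the interval under consideration.

\subsubsection*{Step 1: the sheet without wave}

Take $\ell=\ell_0$. Then $\alpha\le Pe^{4L}$ and $\Phi\ell^{-2}\le Pe^{-2dL}$. For $\mc N_k(U)=\sup_s\big(e^{-4L}|\om|_k+\kappa^{-1}|A|_k\big)$, Lemmas \ref{l:transp} and \ref{l:bil} give
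\[
\mc N_k\big(\mc D^{-1}\mc Q(U,\tilde U)\big)\le Pe^{-L}\,\mc N_{k+3}(U)\,\mc N_{k+3}(\tilde U)\,.
\]
Set $U^0=(0,A^0)$ and $U^{m+1}=U^0+\mc D^{-1}\mc Q(U^m,U^m)$. Since $\mc N_k(U^0)\le P$, an induction gives $\mc N_k(U^{m+1}-U^m)\le Pe^{-(m+1)L}$. The error left by $U^{m+1}$ is $\mc Q(U^m,U^m)-\mc Q(U^{m+1},U^{m+1})$. For $k\le2d$, passing to its $C^k$ norm costs at most $e^{5d^2L}$.

We stop after $2d^3$ iterations, and call the result $U^b=(\om^b,A^b)$. Its error is less than $\frac12e^{-d^3L}$ in $C^{2d}$, and
\begin{equation}\label{eq:bg}
|A^b-A^0|_k\le P\kappa e^{-L}\,,\qquad|\om^b|_k+\big|\{A^b,\Delta A^b\}\big|_k\le Pe^{3L}\,.
\end{equation}
By \eqref{eq:sizes} and \eqref{eq:sup}, the last two functions are at most $Pe^{(3-d)L}$ in $L^\infty$. They satisfy the same bound in the norm $|\cdot|_k$ associated with $\ell_1$.

From now on $\ell=\ell_1$, so that $\Phi\ell^{-2}=1/\alpha$. Consider the region $\{|\hx|\le3R,\ 2/R\le|\hy|\le5R/2\}$. The backward trajectories from this region stay in $\{|z|\le Pe^{-4L}\}$, where $|V_1/x+S|+|V_2/y-S|\le P|z|^2$. So $\hx$ and $\hy$ vary along them by relative amounts $O(Pe^{-8L})$. Hence $|A^0-\kappa\Phi\hy|\le P\kappa\Phi e^{-8L}$ in that region. Interpolating with $|A^0|_k\le P\kappa$ and using \eqref{eq:bg}, we get
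\begin{equation}\label{eq:unif}
\big|\pa_{\hx}^m\pa_{\hy}^l(A^b-\kappa\Phi\hy)\big|\le P\kappa\Phi\,e^{-L}\qquad\text{for }e^{-10K'}\le|\hx|,|\hy|\le2R\,.
\end{equation}

\subsubsection*{Step 2: the linear wave}

Define
\[
\phi=\vartheta(\hx/R)\,\vartheta(\hy/R)\;\pa_{\hx}^{-2n}\pa_{\hy}^{-2}\om_*\,,
\]
where the primitives vanish on the axes. This function is odd in both variables, it is supported in the region of \eqref{eq:unif}, and its derivatives are bounded by $P$. On its support, a primitive of order $m\ge1$ in one variable costs a factor $Ce^{10K'}(2R)^{m-1}$, while $m$ derivatives of the cut-off gain $R^{-m}$. Thus
\begin{equation}\label{eq:target}
\big\|\pa_{\hx}^{2n}\pa_{\hy}^2\phi-\om_*\big\|_{L^\infty}\le C_*e^{-K'}\,.
\end{equation}

On $[s_2-1,s_3]$, we define the nonnegative and nondecreasing functions
\[
I_0=\chi(s-s_2+1)\,,\qquad I_{2m+1}=\int_{s_2-1}^s\alpha^{-1}I_{2m}\,,\qquad I_{2m+2}=\int_{s_2-1}^s\alpha\,I_{2m+1}\,.
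\]
The integrand of $I_{2m}$ is a product of $m$ ratios of values of $\alpha$, taken over disjoint intervals. Each ratio is at most $Pe^{2L}$. The total positive variation of $\log\alpha$ is at most $2nL+CnK$. Hence
\begin{equation}\label{eq:I}
I_{2m}\le P\,e^{2L\min(m,n)}\frac{Q^{2m}}{(2m)!}\quad\text{for all }m\,,\qquad\qquad I_{2n}(s_3)\ge e^{2nL}/P\,.
\end{equation}
For the lower bound, we restrict the variables to unit intervals around the $n$ successive minima and maxima of $\alpha$.

We choose the amplitude $\varsigma=\kappa^{-2n}/I_{2n}(s_3)\approx e^{-nL}$, and set
\[
\varphi=\varsigma\sum_{m=0}^n\kappa^{2m}I_{2m}\,\pa_{\hx}^{2m}\phi\,,\qquad\beta=-\varsigma\sum_{m=0}^n\kappa^{2m+1}I_{2m+1}\,\pa_{\hx}^{2m+1}\phi\,.
\]
At fixed $(\hx,\hy)$, these functions satisfy
\begin{equation}\label{eq:lin}
\pa_s\beta+\kappa\alpha^{-1}\pa_{\hx}\varphi=0\,,\qquad\pa_s\varphi+\kappa\alpha\,\pa_{\hx}\beta=\varsigma\dot I_0\,\phi-\varsigma\kappa^{2n+2}\dot I_{2n+2}\,\pa_{\hx}^{2n+2}\phi\,.
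\end{equation}
The linear wave is $Z^0=(\pa_{\hy}^2\varphi,\Phi\beta)$. The seed is $\Sigma=(\varsigma\dot I_0\,\pa_{\hy}^2\phi,0)$; it vanishes for $s\ge s_2$. By \eqref{eq:I}, the terms $m<n$ of $\varphi$ are $O(Pe^{-L})$. The coefficient of the term $m=n$ increases from $0$ to $1$.

\subsubsection*{Step 3: the nonlinear correction}

We measure the correction against a slightly faster amplifier. With $\tilde\kappa=\kappa e^{\nu L}$, let
\[
G=\varsigma\sum_{m\ge0}\tilde\kappa^{2m}I_{2m}\,,\qquad H=\varsigma\sum_{m\ge0}\tilde\kappa^{2m+1}I_{2m+1}\,.
\]
These functions are nondecreasing, and
\begin{equation}\label{eq:GH}
\int_{s_2-1}^s\kappa\alpha H\le e^{-\nu L}G\,,\qquad\int_{s_2-1}^s\kappa\alpha^{-1}G=e^{-\nu L}H\,.
\end{equation}
From \eqref{eq:I}, the bound $\alpha\ge e^{2\gamma L}/P$ and the relation $2n\nu=\gamma-2\nu$, we get
\begin{equation}\label{eq:GH2}
G\le Pe^{(\gamma-2\nu)L}\,,\qquad\alpha^{-1}G\le Pe^{-\gamma L}\,,\qquad H\le P\kappa e^{-\gamma L}\,.
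\end{equation}
For $Z=(w,B)$, let $\mc M_k(Z)$ be the least $c$ such that $|w|_k\le cG$ and $|B|_k\le cH$ at all times. Then $\mc M_k(Z^0)\le P$.

Let $U=(\om,A)$ satisfy $|A|_{k+3}\le P\kappa$ and $\alpha^{-1}|\om|_{k+3}\le Pe^{-\gamma L}$. By \eqref{eq:GH2}, this is the case of $U^b+\tilde Z$ whenever $\mc M_{k+3}(\tilde Z)\le P$. Lemmas \ref{l:transp} and \ref{l:bil}, together with \eqref{eq:GH}, give
\begin{equation}\label{eq:contr}
\mc M_k\Big(\mc D^{-1}\mc Q(U,Z)\Big)+\mc M_k\Big(\mc D^{-1}\mc Q(Z,U)\Big)\le Pe^{-\nu L}\mc M_{k+3}(Z)\,.
\end{equation}
We define
\[
Z^{m+1}=\mc D^{-1}\Big(\Sigma+\mc Q(U^b+Z^m,U^b+Z^m)-\mc Q(U^b,U^b)\Big)\,.
\]

We claim that $\mc M_k(Z^1-Z^0)\le Pe^{-\gamma L}$. Indeed, replace $V$ by $SEz$, $A^b$ by $\kappa\Phi\hy$ and $\Delta$ by $\pa_y^2$. Then the terms which are linear in $Z^0$ and do not contain $\om^b$ are exactly those of \eqref{eq:lin}. The remaining terms are the following.
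\begin{itemize}
\item The last term of \eqref{eq:lin}. Its time integral is at most $P\varsigma\kappa^{2n+2}I_{2n+2}\le Pe^{-\gamma L}G$.
\item The term $(V-SEz)\cdot\nabla Z^0$. Its $\mc M_k$ norm is at most $P\sup\ell_1^2\le e^{-L}$.
\item The terms containing $A^b-\kappa\Phi\hy$. By \eqref{eq:unif}, they gain a factor $e^{-L}$ with respect to \eqref{eq:contr}.
\item The terms coming from $\pa_x^2$. They gain a factor $\alpha^{-2}$, because
\[
\Delta=\delta^{-2}\big(\pa_{\hy}^2+\alpha^{-2}\pa_{\hx}^2\big)\,,\qquad\Delta^{-1}\pa_{\hy}^2\varphi=\delta^2\varphi-\alpha^{-2}\Delta^{-1}\pa_{\hx}^2\varphi\,.
\]
\item The terms containing $\om^b$, and $\mc Q(Z^0,Z^0)$. By \eqref{eq:bg}, \eqref{eq:GH} and \eqref{eq:GH2}, they contribute at most $Pe^{-\gamma L}$.
\end{itemize}
This proves the claim. By \eqref{eq:contr}, it follows that $\mc M_k(Z^{m+1}-Z^m)\le Pe^{-\gamma L-m\nu L}$. We stop at the first $m\ge2d^3/\nu$. We extend $Z^m$ by $0$ for $s\le s_2-1$, and set $(\om,A)=U^b+Z^m$. Then
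\begin{equation}\label{eq:final}
\mc M_k(Z^m-Z^0)\le Pe^{-\gamma L}\,,\qquad\text{and thus}\qquad\big|\om-\pa_{\hy}^2\varphi\big|_k\le Pe^{-2\nu L}\,.
\end{equation}

\subsubsection*{Step 4: end of the proof}

The construction consists of finitely many operations, each of which is continuous with respect to $V$ and $\om_*$. Item (i) follows from Lemma \ref{l:traj}, from \eqref{eq:sizes} and from the conservation of area.

As in Step 1, the error in \eqref{eq:ext} is $\Sigma$, plus a term bounded by $e^{-d^3L}$ in $C^{2d}$. We have $\|\Sigma\|_{C^k}\le Pe^{-nL+k(d+4)L}$ and $n=d^2$. This gives (ii).

Item (iv) follows from \eqref{eq:target}, \eqref{eq:final} and Lemma \ref{l:traj}. Indeed, at time $s_3$ and in the new units, $\ell_1=e^{\gamma L}$ and $\delta=e^{-\gamma L}$.

It remains to prove (iii). For $s\le s_2-1$ we use the norms associated with $\ell_0$. By \eqref{eq:bg} and \eqref{eq:final}, $\|\om\|_{L^\infty}\le C_*$. By \eqref{eq:sup}, $\|\pa_x\BS\om\|_1\le1$. The remaining entries of $\nabla\BS\om$ are given by the divergence and the curl, so $\|\nabla\BS\om\|_{L^\infty}\le C_*$.

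Next, $|b|\le P\kappa\ell_1\le e^{-dL}$ and $\|b\cdot\nabla F\|_k\le P\kappa\|F\|_{k+1}$. It follows that $|(b\cdot\nabla)\nabla u|\le P\kappa$. It also follows that all the entries of $\nabla(b\cdot\nabla b)$ are $O(P\kappa^2)$, except
\[
\pa_y(b\cdot\nabla b_1)=-\{A,\Delta A\}+O(P\kappa^2)\,.
\]
By \eqref{eq:bg}, \eqref{eq:unif} and \eqref{eq:final},
\[
\|\{A,\Delta A\}\|_{L^\infty}\le Pe^{(3-d)L}+\kappa\alpha\|\pa_{\hx}\pa_{\hy}^2\beta\|_{L^\infty}+Pe^{-\gamma L}\kappa\alpha H\,.
\]
The integral of the last term is at most $Pe^{-\gamma L}G\le1$. That of the second term is at most
\[
\varsigma\sum_{m=1}^{n+1}\kappa^{2m}I_{2m}(s_3)\,\|\pa_{\hx}^{2m}\pa_{\hy}^2\phi\|_{L^\infty}\le C_*+Pe^{-L}\,.
\]
Thus $\int\mc F\le C_*$.

Finally, $|j|\le P\kappa\Phi y^{-2}+P\kappa$ on the sheet. So $\|j\|_{L^q}\le P\kappa\Phi\delta^{-2+1/q}+P\kappa$, which is at most $e^{-L/4}$ for $q\le d/5$. At time $s_2$ and on the line $x=0$, the function $A$ vanishes near $y=0$, and exceeds $\kappa\Phi/2$ at $y=\delta$. Hence $\sup|\pa_y^2A|\ge\kappa\alpha\approx e^{7L/2}$, whereas $|\pa_x^2A|\le P\kappa$. The proposition is proved.\qed

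\section{Proof of Theorem \ref{th:main}}\label{s:proof}

Fix a sequence of parameters as in Subsection \ref{ss:param}. We divide the proof into four steps.

\subsubsection*{Step 1: coupling the generations}

Each generation moves in the velocity field of the other ones. We solve this coupling by a fixed point argument. For $i\ge0$, let $\mc C_i$ be the set of functions $\om_i$ on $[0,T]\times\R^2$, odd in $x$ and in $y$, with Lipschitz norm at most $N_i$, which satisfy the following two conditions.
\begin{enumerate}[(C1)]
\item If $i\ge1$, then in the units of generation $i-1$ the function $\om_i$ is supported in $\{|x|\le1,\ |y|\le e^{-L}\}$, and $\|\om_i\|_{L^1}\le e^{-L}$. If $i\ge2$, it vanishes before the birth of generation $i$. If $i=0$, it is supported in $B(0,e^{2d_0L_0})$.
\item For $t\ge t_i$, in the units of generation $i$, the function $\om_i$ vanishes for $|y|<e^{-14K}$, and $|\nabla\BS\om_i-K\sigma^0(s,\rho)E|\le K^{1/2}$.
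\end{enumerate}
The set $\mc C_i$ is convex, and compact for the uniform topology. For $N_i$ large, it is not empty: by Lemma \ref{l:strain}, it contains the model vorticity associated with a constant $a$, switched on just before $t_i$.

Given $(\om_m)_m\in\prod_m\mc C_m$, we define new vorticities. We first describe the field of the older generations. For $i\ge1$, let $V_i^<=\sum_{m<i}\BS\om_m$. Generation $1$ is considered to be released at time $0$. After the release of generation $i$, we define $a_i$ by $\nabla V_i^<(0)=K_ia_iE$, in the units of generation $i$. At those times, the strain $\sigma^0$ of each older generation equals $1$ at the origin. So (C2) gives
\begin{equation}\label{eq:amb}
Q_ia_i=1+a_{i-1}+O\big(K_{i-1}^{-1/2}\big)\,,\qquad a_0=0\,.
\end{equation}
By induction, $a_i\in[1/(2Q_i),2/Q_i]$. We extend $a_i$ by a constant after time $T$, and denote by $\Omega_i$ the corresponding solution of the model.

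In the units of generation $i-1$, the stream function of $V_i^<$ is harmonic in $B(0,e^{-14K})$, it is odd in both variables, and its Hessian is $O(K)$. So it is a multiple of $xy$, plus a harmonic remainder $O(e^{CK}|z|^4)$. We cut off this remainder between the radii $e^{-L}$ and $2e^{-L}$.

We now turn to the younger generations, in the units of generation $i$. By (C1), the function $\sum_{m>i}\om_m$ has zero mean, has $L^1$ norm at most $2e^{-L}$, and is supported in $\{|x|\le1,\ |y|\le e^{-L}\}$. We multiply its stream function by an even cut-off in $y$, equal to $0$ for $|y|\le e^{-15K}$ and to $1$ for $|y|\ge e^{-14K}/2$. The $C^k$ norm of the result is at most $e^{C_kK-L}$.

The sum of the two modified fields is a field $V_i$ which satisfies the bounds on $V^r$ in \eqref{eq:hypV}. For $i=0$, only the second one is present. We can now define the new generations.
\begin{itemize}
\item For $i=0$ and $i=1$, we apply Proposition \ref{p:active} with $V_i$, $s_-=0$ and the datum $\big(\om_{\widetilde\Omega_i}(0),0\big)$.
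\item For generation $i+1\ge2$, we first apply Proposition \ref{p:sheet} with $V=V_{i+1}^<$. Condition \eqref{eq:hypV2} follows from (C2) and from the bound on the harmonic remainder. Let $s_-'$ be the release time in the units of generation $i+1$. We take as target
\[
\om_*(\hx,\hy)=\frac\tau{\tau'}\;\om_{\widetilde\Omega_{i+1}}\big(s_-',e^{\gamma L}\hx,e^{-\gamma L}\hy\big)\,,\qquad\gamma=\gamma(d')\,.
\]
By \eqref{eq:amb}, $K'\int_{s'_-}^0a_{i+1}=\gamma L+O(K)$. For negative times the model is a translation, so Lemma \ref{l:model} shows that $\om_*$ has the required support. By item (iv) of Proposition \ref{p:sheet}, the assumptions \eqref{eq:hypV}--\eqref{eq:hypS} hold at the release, with $M=L$. We then continue up to time $T$ by Proposition \ref{p:active}, with $V_{i+1}$.
\end{itemize}
The two propositions show that the new vorticities satisfy (C1) and (C2). Their Lipschitz norms have bounds which do not depend on the $N_m$, and we take $N_i$ larger than those bounds. The map so defined is continuous for the product topology. Indeed, the external fields are only used where they are harmonic, and the tails $\sum_{m>m_0}\om_m$ are uniformly small in $L^1$.

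By the Schauder--Tychonoff theorem, there is a fixed point. We denote the corresponding pairs by $(\om_i,A_i)$, in the original units, with $A_i=0$ before birth. We set
\[
\bar\om=\sum_i\om_i\,,\qquad\bar u=\BS\bar\om\,.
\]
The sum is finite at each time $t<T$. The supports of the generations are pairwise disjoint. Near the support of generation $i$, the cut-offs above equal $1$ whenever the field they multiply is not zero. So each generation is transported by $\bar u$ itself. We also note that $\|\bar u\|_{L^\infty}\le e^{L_1}$.

\subsubsection*{Step 2: size of the force}

For $i\ge2$, let $\bar A_i$ be transported by $\bar u$ on all of $[0,T[\,$, and equal to $A_i$ at the release. Then $\bar A_i=A_i$ after the release. We set $\bar A=\sum_i\bar A_i$ and $\bar b=\nabla^\perp\bar A$; the convergence is checked below. The pair $(\bar u,\bar b)$ solves \eqref{eq:MHD} with a force
\[
f=\BS\big(\pa_t\bar\om+\bar u\cdot\nabla\bar\om-\{\bar A,\Delta\bar A\}\big)
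\]
in the first equation only.

We divide $[0,T[$ into consecutive intervals $\mc I_l$, three for each generation $i\ge1$, and attach a number $\Lambda_l$ to each of them:
\[
\begin{array}{c|ccc}
\mc I_l&\text{from the release of generation $i$ to }s_1&[s_1,s_2]&[s_2,s_3]\\ \hline
\log\Lambda_l&L_i&d_iL_i&d_i^2L_i
\end{array}
\]
We write $d(l)=d_i$. Then $\Lambda_{l+1}\ge\Lambda_l^{d(l)}$ and $d(l)\to+\infty$.

Fix $k\ge6$. We claim that, for all large $l$, the following bounds hold on $\mc I_l$:
\begin{gather}
\|(\bar u,\bar b)\|_{H^{k+5}}\le\Lambda_l^{C_k}\,,\qquad\int_0^{\sup\mc I_l}\|\nabla\bar u\|_{L^\infty}\le C\log\Lambda_l\,,\label{eq:crude}\\
\|f\|_{H^{k+4}}+\Big\|\bar A-\sum_mA_m\Big\|_{H^{k+8}}\le\Lambda_l^{C_k-d(l)}\,.\label{eq:force}
\end{gather}
If $d_0$ is large enough in terms of $k$, they hold for all $l$.

Consider first $\bar u$. After its release, generation $m$ contributes at most $CK_m(1+\max(s,0))$ to the integral in \eqref{eq:crude}, by Proposition \ref{p:active}. This is at most $Cd_m^2L_m$ in total. Before its release, it contributes at most $K_m$. Since $\sum_{m<i}d_m^2L_m\le L_i$, the integral is bounded as claimed. The Sobolev bounds for $\bar u$ and for the $A_m$, at any fixed order, follow in the same way from Proposition \ref{p:active}(iv), Proposition \ref{p:sheet}(i) and \eqref{eq:scales}. Only finitely many generations have $d_m$ too small for that order. They are smooth up to time $T$, so their contribution is bounded.

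As a consequence, transport by $\bar u$ between two times of $[0,\sup\mc I_l]$ costs at most $\Lambda_l^{C_k}$ in $H^{k+8}$. We apply this backwards from the release of generation $i+1$, and use Proposition \ref{p:sheet}(i) and (ii). We find
\[
\|\bar A_{i+1}-A_{i+1}\|_{H^{k+8}}\le
\begin{cases}
e^{(C_k-d_i)d_i^2L_i}&\text{between birth and release,}\\
e^{(C_k-2d_i)L_i}&\text{before birth.}
\end{cases}
\]
Summing over the generations gives the second part of \eqref{eq:force}, and the bound on $\bar b$. It also shows that $\bar A(0)\in C^\infty_c$.

The curl of $f$ is the error of Proposition \ref{p:sheet}(ii), plus the difference between the Lorentz terms of $\sum_mA_m$ and of $\bar A$. It has zero mean, and is supported in a ball of radius $e^{2L_1}\le\Lambda_l^2$. This gives the first part of \eqref{eq:force}, and proves the claim.

\subsubsection*{Step 3: removing the force}

Let $\bar X$ be the flow of $\bar u$, and let $b_\circ=\bar b(0)$. By \eqref{eq:crude} and \eqref{eq:force}, condition \eqref{eq:H1} holds on $\mc I_l$ with $\Lambda=\Lambda_l^{C_k}$. By items (iii) of Propositions \ref{p:active} and \ref{p:sheet}, and by \eqref{eq:force},
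\[
|\mc I_l|\le C_*\tau_i\qquad\text{and}\qquad\int_{\mc I_l}\mc F(\bar u,\bar b)\,\dd t\le C_*/\tau_i\,.
\]
So \eqref{eq:H2} holds as well, with $\mu=K_i^{1/2}/\tau_i$. For $d(l)$ large in terms of $k$, Proposition \ref{p:stab} therefore gives the implication
\begin{equation}\label{eq:back}
\mc E_k(\sup\mc I_l)\le\Lambda_l^{-d(l)}\qquad\Longrightarrow\qquad\sup_{\mc I_l}\mc E_k\le\Lambda_l^{-d(l)/2}\,.
\end{equation}
Since $\Lambda_l^{-d(l)/2}\le\Lambda_{l-1}^{-d(l-1)}$, this implication can be iterated backwards.

Let now $k$ be the integer of Theorem \ref{th:main}. We choose $d_0$ so large that $\|b_\circ\|_{C^{k+2}}\le1$ and that \eqref{eq:back} holds for all $l$. For each $m$, let $(u^m,b^m)$ be the solution of \eqref{eq:MHD} which equals $(\bar u,\bar b)$ at time $\sup\mc I_m$. We let its Lagrangian map coincide with $\bar X$ at that time. By \eqref{eq:back}, this solution exists back to $t=0$. Returning to Eulerian variables, we get
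\begin{equation}\label{eq:close}
\big\|(u^m,b^m)-(\bar u,\bar b)\big\|_{H^k}\le\Lambda_l^{-d(l)/4}\qquad\text{on }\mc I_l\,,\quad l\le m\,.
\end{equation}
For any larger Sobolev index, the same bound holds for all $l$ beyond some value independent of $m$. By \eqref{eq:Hk}, that regularity propagates back to $t=0$.

Hence the sequence is bounded in every Sobolev space, on every compact subinterval of $[0,T[\,$. A subsequence converges locally to a solution $(u,b)\in C\big([0,T[\,;H^\infty\big)$ of \eqref{eq:MHD}. The limit satisfies \eqref{eq:close} for all $l$. Moreover, $(u,b)-(\bar u,\bar b)$ tends to $0$ in every Sobolev space as $t\to T$. Finally, the supports of $(\om^m,b^m)$ are carried by velocities bounded by $2e^{L_1}$. So $\om(0)$ and $b(0)$ are supported in $B(0,e^{2L_1})$.

\subsubsection*{Step 4: end of the proof}

By Lemma \ref{l:model} and Proposition \ref{p:active}, we have $\|\om_i(t)\|_{L^\infty}\ge1/\tau_i$ for $t_i\le t<T$. The supports are disjoint, and $t_{i+1}-t_i\ge\tau_i$ for $i\ge1$. This gives the two assertions on $\om$ in (i). In particular, the lifespan is exactly $T$. The assertion on $j$ follows from Proposition \ref{p:sheet}(iii).

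Let $q<+\infty$. For $i$ large, the two propositions give $\|(\om_{i+1},\Delta A_{i+1})\|_{L^q}\le\tau_i^{-1}e^{-L_i/(5q)}$ at all times. This is summable by \eqref{eq:scales}, which proves the $L^q$ bounds in (ii).

Each generation is smooth up to time $T$. The supports shrink to the origin, and the $L^1$ norms of the $\om_i$ are summable. This proves (iii).

It remains to measure the data. Recall that $A_0=A_1=0$. Items (iii) of the two propositions, \eqref{eq:scales}, \eqref{eq:force} and \eqref{eq:close} give
\[
\|b(0)\|_{H^k}+\sup_{t<T}\|b(t)\|_{L^\infty}\le Ce^{-d_0L_1/4}\,.
\]
We also have $\|u(0)\|_{H^k}\le e^{C_kL_1}$ and $1\le\|\om(0)\|_{L^\infty}\le C_*$, where $C_*$ depends only on $d_0$ and $W_0$. We replace $(u,b)$ by the solution
\[
\theta\,e^{-2L_1}\,(u,b)\big(\theta t,e^{2L_1}z\big)\,,\qquad\theta=1/\|\om(0)\|_{L^\infty}\,.
\]
Now $\om_0$ and $b_0$ are supported in the unit disc, and $\|\om_0\|_{L^\infty}=1$. The lifespan is at most $T_*:=2d_0^3C_*$. The other norms have been multiplied by at most $e^{C_kL_1}$. Hence, if $d_0$ is large in terms of $k$ and $N$, all the bounds of the theorem hold with
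\[
\veps=e^{-d_0L_1/5}\,,\qquad L_1=d_0^3W_0K_0\,.
\]
We fix such a $d_0$, take $W_0=W_*(d_0)$, and let $K_0$ range over $[K_*(d_0,W_0),+\infty[\,$. Then $\veps$ takes every small enough value, while $T_*$ does not change. Theorem \ref{th:main} is proved.\qed

\end{document}
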